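\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\mfo}{\mathfrak{o}}
\newcommand{\mfO}{\mathfrak{O}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfd}{\mathfrak{d}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfA}{\mathfrak{A}}
\newcommand{\mfB}{\mathfrak{B}}
\newcommand{\mfP}{\mathfrak{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sy}[1]{\langle #1\rangle}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}
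\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\M}{M}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title[Irreducible representations of $\GL_N$]{The irreducible representations of $\GL_N$ over finite local principal ideal rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mfo$ be a compact discrete valuation ring with maximal ideal $\mfp$ and residue field $\F_q$ of characteristic $p$. Stasinski and Stevens constructed the regular representations of $G_r=\GL_N(\mfo/\mfp^r)$. We give a recursive construction of all the irreducible representations of $G_r$, without repetition and with no hypothesis on $N$, $r$ or $p$. It shows that their dimensions are values at $q$ of finitely many polynomials depending only on $N$ and $r$.

We use the construction to disprove Onn's conjecture that the algebra $\C[G_r]$ depends on $\mfo$ only through $q$: it fails for all $r\geq3$ and $p\geq5$. For $p>8r$, two rings give isomorphic group algebras for every $N$ if and only if their quotients of length $r-1$ are isomorphic.
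\end{abstract}

\maketitle

\section{Introduction}

Let $\mfo$ be the valuation ring of a non-Archimedean local field $F$. Write $\mfp$ for its maximal ideal, $\F_q$ for its residue field and $p$ for the characteristic of $\F_q$. Put $\mfo_r=\mfo/\mfp^r$ and $G_r=\GL_N(\mfo_r)$, where $r\geq2$. The restriction of an irreducible representation of $G_r$ to the last congruence kernel determines a similarity class in $\M_N(\F_q)$, and the representation is \emph{regular} if this class consists of cyclic matrices. For even $r$ the regular representations were found by Shintani \cite{Sh} and Hill \cite{Hi2}. For odd $r$ they were constructed by Krakovski, Onn and Singla \cite{KOS} when $p\neq2$, and by Stasinski and Stevens \cite[Theorem~4.10]{SS} for all $p$. The latter authors asked for a construction covering both the regular representations and the supercuspidal types of Bushnell and Kutzko \cite{BK}.

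Several families of non-regular representations are also known. Hill \cite{Hi3} treated the strongly semisimple representations, and Monteiro \cite{Mo} the larger class of stable ones, completely so for even $r$. Singla \cite{Si1} reduced the case $r=2$ to centralisers in $\GL_N(\F_q)$, and Onn, Prasad and Singla \cite{OPS} dealt with $N=3$ for $p>3$. Hill's Jordan decomposition \cite{Hi1}, made explicit for even $r$ by Chen \cite{Ch}, reduces the general problem to nilpotent classes. For these only partial results have been available; see the introduction of \cite{Ch}.

In this paper we remove the hypothesis on the class altogether (Theorem~\ref{thm:main}). Every irreducible representation of $G_r$ has the form
\[
\Ind_{B^\times}^{G_r}(\kappa\otimes\rho),
\]
where $B$ is a subalgebra of $\M_N(\mfo_r)$, $\kappa$ extends a Heisenberg representation of $1+\rad B$, and $\rho$ is an irreducible representation of $(B/\rad B)^\times$, which is a product of general linear groups over finite fields. The data are produced by a canonical recursion, and the representation determines them up to conjugacy once $\kappa$ has been fixed. Each step of the recursion consists of solving additive equations and extending a character of an abelian group. We do not obtain a closed list of the data, such as exists in the regular case. It follows that the dimensions are given by polynomials in $q$ (Corollary~\ref{cor:dim}), as predicted by Onn \cite[\S1.2]{On}.

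Onn also conjectured, in the same place, that $\C[G_r]$ depends on $\mfo$ only through $q$. This holds for $N=2$ \cite{On}, for $r=2$ \cite{Si1}, and for $N=3$ and $p>3$ \cite{OPS}. Hadas \cite{Had} proved that the Witt ring $W(\F_q)$ and $\F_q[[t]]$ give the same group algebra when $p$ is large in terms of $N$ and $r$. The analogue for $\mathrm{SL}_N$ fails in some cases with $p\mid N$ \cite{HS,Ro}, but we know of no earlier counterexample for $\GL_N$; compare \cite[Remark~4.1]{Si2}. We show that for all $p\geq5$ and $r\geq3$ there is an $N$ with
\[
\C[\GL_N(\Z/p^r)]\not\cong\C[\GL_N(\F_p[t]/t^r)].
\]
By Singla's theorem the range of $r$ is best possible. We also prove that $\C[G_r]$ always depends only on $N$ and $\mfo_{r-1}$, and that for $p>8r$ these algebras, taken for all $N$, determine $\mfo_{r-1}$ (Theorem~\ref{thm:ring}).

Some of the ideas have earlier sources. The recursion is modelled on the theorem of Gutkin and Halasi \cite{Hal} for nilpotent algebras over a field, and on Boyarchenko's reduction to strongly Heisenberg representations \cite{Bo}; see \cite{AD} for split basic algebras. Identity \eqref{eq:add} is a form of one of the Dennis--Stein relations \cite{DS}. The shape $\kappa\otimes\rho$ is that of \cite{BK}, and we obtain $\kappa$ by the Sylow subgroup argument of \cite{SS}. The idea of assembling representations from smaller general linear groups is pursued, by other means, in \cite{CMO}. Proposition~\ref{prop:descent} is a variant of the tame descent of Howe and Moy \cite{HM}.

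\subsection*{Organisation of the paper}
In Section~\ref{sec:sub} we show that the stabilisers which arise are unit groups of subalgebras, and in Section~\ref{sec:heis} we extend the Heisenberg lifts. Section~\ref{sec:constr} contains the construction. In Section~\ref{sec:atoms} we extract from the dimensions a pairing on certain representations, called atoms. Sections~\ref{sec:nilp} and~\ref{sec:prod} show how much this pairing remembers, and Section~\ref{sec:ring} applies this to Onn's conjecture. Section~\ref{sec:remarks} records what remains open.

\subsection*{Notation and conventions}
We fix a generator $\varpi$ of $\mfp$, denote reduction modulo $\varpi$ by a bar, and put $l=\lceil r/2\rceil$ and $l'=\lfloor r/2\rfloor$. An \emph{algebra} is an $\mfo$-algebra with identity and finitely many elements. Ideals are two-sided, $\rad$ is the Jacobson radical, and $\ell(X)$ is the length of an $\mfo$-module $X$. Given orthogonal idempotents $e_1,e_2,\dots$, we write $X_{ij}=e_iXe_j$. The prime-to-$p$ part of an integer $n$ is $n_{p'}$.

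Representations are complex, and \emph{characters} are one-dimensional. The set of irreducible representations of $G$ containing a representation $\sigma$ of a subgroup is $\Irr(G\mid\sigma)$. We use the theorems of Clifford and Gallagher \cite[(6.2), (6.11), (6.17)]{Is} freely. We fix an additive character $\psi$ of $\mfo_r$ which is non-trivial on $\mfp^{r-1}$, and for a matrix $\beta$ we put $\psi_\beta(1+x)=\psi(\tr\beta x)$. Orthogonal complements $X^\perp$ refer to the trace form.

\section{Subalgebras attached to characters}\label{sec:sub}

Let $A$ be an algebra, $I\subseteq\rad A$ an ideal and $\theta$ a character of $1+I$. For $x,y\in A$ with $xy,yx\in I$, put
\[
\sy{x,y}=\theta(1+xy)\,\theta(1+yx)^{-1}=\sy{y,x}^{-1}.
\]
If $\sy{x,y}$ and $\sy{x',y}$ are defined, then
\begin{equation}\label{eq:add}
\sy{x+x',y}=\sy{x,y}\sy{x',y'},\qquad\text{where }y'=y(1+xy)^{-1}=(1+yx)^{-1}y.
\end{equation}
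Indeed, $1+(x+x')y=(1+x'y')(1+xy)$ and $1+y(x+x')=(1+yx)(1+y'x')$.

\begin{lem}\label{lem:stab}
The set $A(\theta)=\{a\in A\mid\sy{a,y}=1\text{ for all }y\in I\}$ is a subalgebra containing $I$, and $A(\theta)^\times$ is the stabiliser of $\theta$ in $A^\times$.
\end{lem}
\begin{proof}
The set contains the centre of $A$, and it is closed under addition by \eqref{eq:add}. For $a,b\in A(\theta)$ we have $\theta(1+aby)=\theta(1+bya)=\theta(1+yab)$, so $ab\in A(\theta)$. If $u$ is a unit, then $1+uy=u(1+yu)u^{-1}$, so $u\in A(\theta)$ if and only if $u$ fixes $\theta$. In particular $1+I\subseteq A(\theta)$.
\end{proof}

A \emph{triple} $(B,I,\theta)$ in $A$ consists of a subalgebra $B$, an ideal $I\subseteq\rad B$ of $B$, and a character $\theta$ of $1+I$ with $B(\theta)=B$. Suppose that $\tilde I$ is an ideal of $B$ with $\tilde I^2\subseteq I\subseteq\tilde I\subseteq\rad B$, and that $\tilde\theta$ is a character of $1+\tilde I$ extending $\theta$. With $\tilde B=B(\tilde\theta)$ we obtain a new triple, and we call
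\[
(B,I,\theta)\longrightarrow(\tilde B,\tilde I,\tilde\theta)
\]
a \emph{step}. A triple is \emph{admissible} if it is reached from $(A,0,1)$ by finitely many steps. For an admissible triple, Lemma~\ref{lem:stab} and the Clifford correspondence, applied at each step, show that induction is a bijection
\begin{equation}\label{eq:clifford}
\Irr(B^\times\mid\theta)\longrightarrow\Irr(A^\times\mid\theta).
\end{equation}

If $A=\M_N(\mfo_r)$ and $\tilde\theta=\psi_\beta$, then $\sy{a,y}=\psi(\tr[\beta,a]y)$, so
\begin{equation}\label{eq:psibeta}
\tilde B=\{a\in B\mid[\beta,a]\in\tilde I^\perp\}.
\end{equation}
For instance, for $l\leq i<r$ a single step leads to the triple
\begin{equation}\label{eq:first}
\bigl(\{a\in A\mid[\beta,a]\in\varpi^{r-i}A\},\ \varpi^iA,\ \psi_\beta\bigr).
\end{equation}

\begin{lem}\label{lem:idem}
Let $(B,I,\theta)$ be a triple, and let $e_1,\dots,e_k\in B$ be orthogonal idempotents.
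\begin{enumerate}
\item If $i\neq j$, then $\theta$ is trivial on $1+I_{ij}$.
\item Consider a step such that $\tilde B$ contains the $e_i$. For all $i,j$, the symbol $\sy{x,y}$ formed with $\tilde\theta$ is biadditive on $B_{ij}\times\tilde I_{ji}$ and trivial on $B_{ij}\times I_{ji}$, and its left kernel is $\tilde B_{ij}$.
\end{enumerate}
\end{lem}
\begin{proof}
For $y\in I_{ij}$ with $i\neq j$ we have $\theta(1+e_iy)=\theta(1+ye_i)=1$, which is (i).

On $B\times\tilde I$ the symbol is trivial if $y\in I$ or $x\in\tilde I$. By \eqref{eq:add}, used in each variable, it therefore depends only on $x$ modulo $\tilde I$ and $y$ modulo $I$. Since $y(1+xy)^{-1}\equiv y$ modulo $I$ and $x(1+yx)^{-1}\equiv x$ modulo $\tilde I$, the same identity gives biadditivity. Finally, let $x\in B_{ij}$ and $y\in\tilde I$. As $e_i,e_j\in\tilde B$, we have $\tilde\theta(1+xy)=\tilde\theta(1+xye_i)$ and $\tilde\theta(1+yx)=\tilde\theta(1+e_jyx)$. Thus $\sy{x,y}=\sy{x,e_jye_i}$, which identifies the kernel.
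\end{proof}

By the case $i=j$, if $(B,I,\theta)$ is admissible in $A$, then its \emph{corner} $(B_{ii},I_{ii},\theta)$ is admissible in $A_{ii}$.

\section{Heisenberg lifts and their extensions}\label{sec:heis}

Let $(B,I,\theta)$ be a triple. From now on $P$ denotes $\rad B$. Define the ideal
\[
I^\flat=\{x\in P\mid xP+Px\subseteq I\}.
\]
Since $\varpi\in P$, the group $(1+I^\flat)/(1+I)\cong I^\flat/I$ is an $\F_q$-vector space. Put
\[
I^+=\{x\in I^\flat\mid\sy{x,y}=1\text{ for all }y\in I^\flat\}.
\]

\begin{lem}\label{lem:form}~
\begin{enumerate}
\item The symbol induces a biadditive form on $I^\flat/I$. For $x,y\in I^\flat$, the value of $\theta$ on the group commutator of $1+x$ and $1+y$ is $\sy{x,y}$.
\item We have $\sy{axb,y}=\sy{x,bya}$ for $a,b\in B$ and $x,y\in I^\flat$.
\item The set $I^+$ is an ideal of $B$, and $(1+I^+)/\Ker\theta$ is abelian.
\item We have $I^+=I$ if and only if $P^2\subseteq I$ and the form on $P/I$ is non-degenerate.
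\end{enumerate}
\end{lem}
\begin{proof}
The symbol is trivial when one argument lies in $I$, so \eqref{eq:add} shows that it is well defined and biadditive on $I^\flat/I$. Put $y_1=y(1+x)^{-1}$ and $y_2=y_1(1+y_1)^{-1}$. Then
\[
(1+x)(1+y)(1+x)^{-1}=(1+xy_2)(1+y_1),\qquad1+y=(1+y_1)(1+y_2x).
\]
The value of $\theta$ on the commutator is therefore $\sy{x,y_2}$, and $y_2\equiv y$ modulo $I$. This proves (i). Since $B(\theta)=B$, we have $\theta(1+axby)=\theta(1+xbya)$ and $\theta(1+yaxb)=\theta(1+byax)$. This is (ii), and (iii) follows.

Suppose that $P^2\not\subseteq I$, and let $n\geq2$ be maximal with $P^n\not\subseteq I$. Then $P^n\subseteq I^\flat$. For $a\in P$, $b\in P^{n-1}$ and $y\in I^\flat$ we have $by,ya\in I$, so
\[
\theta(1+aby)=\theta(1+bya)=\theta(1+yab).
\]
Hence $P^n\subseteq I^+$, and $I^+\neq I$. If instead $P^2\subseteq I$, then $I^\flat=P$. This proves (iv).
\end{proof}

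We call the triple \emph{terminal} if $I^+=I$. In that case put $W=P/I$. By (ii), the form on $W$ is the composite of an $\F_q$-bilinear form with a non-trivial character of $\F_q$. The bilinear form is alternating, because $\sy{\lambda x,x}=1$ for $\lambda\in\mfo$. Thus $|W|^{1/2}$ is a power of $q$. Non-degeneracy implies that $1+P$ has a unique irreducible representation $\eta$ containing $\theta$, and that $\dim\eta=|W|^{1/2}$ \cite[Lemma~3.2]{SS}. By (ii) again, for orthogonal idempotents the form pairs $W_{ij}$ perfectly with $W_{ji}$. In particular, corners of terminal triples are terminal.

\begin{lem}\label{lem:ext}
For a terminal triple, $\eta$ extends to a representation $\kappa$ of $B^\times$.
\end{lem}
\begin{proof}
Write $1$ as a sum of primitive orthogonal idempotents $e_i\in B$, and put
\[
\mfd=\bigoplus_iP_{ii},\qquad\mfn=\bigoplus_{i<j}B_{ij},\qquad W_0=\bigoplus_iW_{ii},\qquad W_-=\bigoplus_{i>j}W_{ij}.
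\]
The form is non-degenerate on $W_0$, and $|W|=|W_0||W_-|^2$. Hence $1+\mfd$ has a representation $\eta_0$ of dimension $|W_0|^{1/2}$ on which $1+(\mfd\cap I)$ acts by $\theta$. Inflate $\eta_0$ to $1+\mfd+\mfn=(1+\mfd)\ltimes(1+\mfn)$. By Lemma~\ref{lem:idem}\,(i), $\theta$ is trivial on $1+(\mfn\cap I)$, so the intersection of $1+\mfd+\mfn$ with $1+I$ acts by $\theta$. We may therefore extend $\eta_0$ to $1+\mfd+\mfn+I$ by letting $1+I$ act by $\theta$.

Now induce to $1+\mfn+P$. The index is $|W_-|$, so the result has dimension $|W|^{1/2}$. As $1+I$ acts on it by $\theta$, it extends $\eta$. The group $1+\mfn+P$ is a Sylow $p$-subgroup of $B^\times$, being the preimage of a product of unitriangular groups. An invariant irreducible representation of a normal $p$-subgroup which extends to a Sylow $p$-subgroup extends to the whole group \cite[Lemma~4.8]{SS}. This applies to $\eta$, which is invariant by its uniqueness.
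\end{proof}

\section{Construction of irreducible representations}\label{sec:constr}

If a triple is not terminal, then Lemma~\ref{lem:form}\,(iii) allows us to extend $\theta$ to a character $\theta^+$ of $1+I^+$. We call $(B,I,\theta)\to(B(\theta^+),I^+,\theta^+)$ a \emph{canonical step}; the only choice in it is that of $\theta^+$. A \emph{complete sequence} is a sequence of canonical steps ending in a terminal triple. Along such a sequence the ideals grow strictly and the algebras shrink:
\[
I_0\subset I_1\subset\dots\subset I_s=I\subseteq P\subset B=B_s\subseteq\dots\subseteq B_1\subseteq B_0.
\]
Thus every sequence of canonical steps can be completed. We extend characters from $1+I_0$ up to $1+I$, take the Heisenberg lift to $1+P$, extend it to $B^\times$, and induce.

\begin{thm}\label{thm:main}
Let $(B_0,I_0,\theta_0)$ be an admissible triple in an algebra $A$. Choose representatives $\tau$ for the $B_0^\times$-conjugacy classes of complete sequences starting from it. For each $\tau$, with last triple $(B,I,\theta)$, fix an extension $\kappa$ as in Lemma~\ref{lem:ext}. Then the representations
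\[
\pi(\tau,\rho)=\Ind_{B^\times}^{A^\times}(\kappa\otimes\rho),\qquad\rho\in\Irr\bigl((B/P)^\times\bigr),
\]
are irreducible and pairwise non-isomorphic, and they exhaust $\Irr(A^\times\mid\theta_0)$.

In particular, let $A=\M_N(\mfo_r)$. Starting from $(A,0,1)$ we obtain all of $\Irr(G_r)$. Starting from \eqref{eq:first} with $i=l$ we obtain $\Irr(G_r\mid\psi_\beta)$, for an arbitrary matrix $\beta$.
\end{thm}
\begin{proof}
Consider a triple $(B,I,\theta)$ which is not terminal. By Lemma~\ref{lem:form}\,(iii), the restriction to $1+I^+$ of an element of $\Irr(B^\times\mid\theta)$ is a sum of characters $\theta^+$, and these form one $B^\times$-orbit. By Lemma~\ref{lem:stab} and the Clifford correspondence, induction identifies $\Irr(B^\times\mid\theta)$ with the disjoint union of the sets $\Irr(B(\theta^+)^\times\mid\theta^+)$, taken over representatives of the orbits. Iterating, we find that $\Irr(B_0^\times\mid\theta_0)$ is the disjoint union over $\tau$ of the sets $\Irr(B^\times\mid\theta)$ belonging to the last triples. For a terminal triple this set is $\Irr(B^\times\mid\eta)$, and by Gallagher's theorem it consists of the distinct representations $\kappa\otimes\rho$. Now apply \eqref{eq:clifford}.
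\end{proof}

For any terminal admissible triple, the group $L=(B/P)^\times$ is a product of groups $\GL_n(\F_{q^d})$, and
\begin{equation}\label{eq:dim}
\dim\Ind_{B^\times}^{A^\times}(\kappa\otimes\rho)=|A^\times|\,q^{-(\ell(I)+\ell(P))/2}\,\frac{\dim\rho}{|L|}.
\end{equation}
We recall Green's theorem \cite{Gr}. The irreducible representations of $\GL_n(\F_Q)$ are indexed by the functions $\omega\mapsto\lambda(\omega)$ from Frobenius orbits in $\overline\F{}_Q^\times$ to partitions such that $\sum|\omega||\lambda(\omega)|=n$. The dimension is
\begin{equation}\label{eq:green}
Q^b\,|\GL_n(\F_Q)|_{p'}\prod_\omega\prod_u(Q^{|\omega|u}-1)^{-1},
\end{equation}
where $u$ runs through the hook lengths of $\lambda(\omega)$. The integer $b\geq0$ vanishes if every $|\lambda(\omega)|\leq1$.

\begin{cor}\label{cor:dim}
For each $N$ and $r$ there is a finite set of polynomials with integer coefficients such that, for every $\mfo$, the dimension of each irreducible representation of $G_r$ is the value at $q$ of one of them.
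\end{cor}
\begin{proof}
Write $L=\prod\GL_{n_i}(\F_{q^{d_i}})$. Every simple $B$-module is a composition factor of $\mfo_r^N$, hence of $\F_q^N$, so $\sum n_id_i\leq N$. The dimension is $q^a\,|\GL_N(\F_q)|_{p'}|L|_{p'}^{-1}\dim\rho$ for an integer $0\leq a\leq rN^2$. The ratio of the group orders and $\dim\rho$ are given by finitely many integer polynomials.
\end{proof}

\section{Atoms and their pairing}\label{sec:atoms}

\emph{In Sections~\ref{sec:atoms}--\ref{sec:prod} we assume that $q>2$.} The symbol $\mfo'$ denotes a second ring with residue field $\F_q$.

The plan is as follows. The simple factors of $B/P$ break a representation into atoms, and the power of $q$ in its dimension is a quadratic function of their multiplicities. We recover the coefficients of this function from the group algebras. In the later sections we recover from these coefficients the multiplication of polynomials over a ramified extension of $\mfo$.

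Let $\mu$ be the group of $(q-1)$th roots of unity in $\mfo$. An \emph{atom of rank $m$} is an irreducible representation $\pi$ of $\GL_m(\mfo_r)$ which is trivial on the scalars $\mu$ and satisfies
\[
(\dim\pi)_{p'}=|\GL_m(\F_q)|_{p'}/(q-1).
\]
Suppose that $\pi$ contains the character of a terminal admissible triple. By \eqref{eq:dim} and \eqref{eq:green}, and because $q>2$, this equation holds if and only if $B/P=\F_q$. In that case $B^\times=\mu\times(1+P)$, so exactly one atom contains $\theta$.

\begin{lem}\label{lem:sum}
Let $(B,I,\theta)$ be admissible in $A$, let $e_1,\dots,e_k\in B$ be orthogonal idempotents with sum $1$, and let $\pi_i\in\Irr(A_{ii}^\times)$ contain $\theta|_{1+I_{ii}}$. Then canonical steps lead to a terminal triple with the same two properties: it contains the $e_i$, and each $\pi_i$ contains the character of the $i$th corner.
\end{lem}
\begin{proof}
It suffices to make one step. On $1+I^+_{ii}$ choose an extension of $\theta$ which occurs in $\pi_i$, and on $1+I^+_{ij}$, for $i\neq j$, take the trivial character. These agree with $\theta$ by Lemma~\ref{lem:idem}\,(i). Since $(1+I^+)/\Ker\theta$ is abelian and $I^+/I=\bigoplus I^+_{ij}/I_{ij}$, they combine to an extension $\theta^+$. For $y\in I^+$ we have
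\[
1+e_iy=\prod_{j\neq i}(1+e_iye_j)\cdot(1+e_iye_i),\qquad1+ye_i=(1+e_iye_i)\prod_{j\neq i}(1+e_jye_i).
\]
Hence $e_i\in B(\theta^+)$.
\end{proof}

Let $\pi_1,\pi_2$ be atoms of ranks $m_1,m_2$, and let $A=\M_{m_1+m_2}(\mfo_r)$, with the two block idempotents $e_1,e_2$. Put
\[
J(\pi_1,\pi_2)=\sum_{x\in A_{12},\ y\in A_{21}}\pi_1(1+xy)\otimes\pi_2^\vee(1+yx).
\]
Here and below, we omit the terms in which $1+xy$, or equivalently $1+yx$, is not invertible. This operator commutes with $A_{11}^\times\times A_{22}^\times$, so it is a scalar.

\begin{lem}\label{lem:J}
Let $(B,I,\theta)$ be admissible in $A$, with $e_1,e_2\in B$, and suppose that $\pi_i$ is induced from $\sigma_i\in\Irr(B_{ii}^\times\mid\theta)$. Then
\[
J(\pi_1,\pi_2)=|I_{12}||I_{21}|\sum_{x\in B_{12}/I_{12},\ y\in B_{21}/I_{21}}\sigma_1(1+xy)\otimes\sigma_2^\vee(1+yx).
\]
If $\pi_1=\pi_2$, the same formula holds for an admissible triple in $\M_{m_1}(\mfo_r)$ whose character occurs in $\pi_1$, with all $B_{ij}$ and $I_{ij}$ replaced by $B$ and $I$.
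\end{lem}
\begin{proof}
Put $g(x,y)=(1+xy,1+yx)$. Then
\[
g(x,y)g(x,z)=g(x,y+z+yxz),\qquad g(x,y)g(z,y)=g(x+z+xyz,y).
\]
Consider one step, and apply the sum over $B_{12}\times B_{21}$ to a vector $\xi$ in the tensor product of the two $\tilde\theta$-eigenspaces. For $z\in\tilde I_{21}$ we have $g(x,z)\xi=\sy{x,z}\xi$. For fixed $x$, the sum over $y$ is invariant under right multiplication by $g(x,z)$. By Lemma~\ref{lem:idem}\,(ii), it therefore kills $\xi$ unless $x\in\tilde B_{12}$. For fixed $y$, the sum over $x\in\tilde B_{12}$ is likewise invariant under $g(z,y)$ for $z\in\tilde I_{12}$, so it kills $\xi$ unless $y\in\tilde B_{21}$. Thus at each step the sum may be restricted to the new algebra. The two identities also show that the final summand depends only on $x$ and $y$ modulo $I$. The proof of the last assertion is identical.
\end{proof}

\begin{lem}\label{lem:h}
There is a symmetric integer-valued function $h$ on pairs of atoms such that
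\[
J(\pi_1,\pi_2)=q^{rm_1m_2+h(\pi_1,\pi_2)}\cdot\begin{cases}1&\text{if }\pi_1\not\cong\pi_2,\\ q-1+q^{-1}&\text{if }\pi_1\cong\pi_2.\end{cases}
\]
Suppose that the corners at $e_1,e_2$ of a terminal admissible triple in a matrix algebra have characters occurring in $\pi_1,\pi_2$. Then $e_1$ and $e_2$ are conjugate in $B$ if and only if $\pi_1\cong\pi_2$, and
\begin{equation}\label{eq:h}
h(\pi_i,\pi_j)=\ell(I_{ij})+\ell(B_{ji})-rm_im_j\qquad(1\leq i,j\leq2).
\end{equation}
\end{lem}
\begin{proof}
We first compute $J(\pi,\pi)$ from a terminal triple with $B/P=\F_q$, by taking the normalised trace of $\sum_{x,y\in B}\kappa(1+xy)\otimes\kappa^\vee(1+yx)$. If $x\in P\smallsetminus I$, then some $g(x,z)$ with $z\in P$ acts by a scalar $\sy{x,z}\neq1$, so the sum over $y$ vanishes. Each $x\in I$ contributes $|B|$. If $x$ is a unit, then $1+xy$ runs through $B^\times$ and is conjugate to $1+yx$, so $x$ contributes $|B^\times|/(\dim\kappa)^2=(q-1)|I|$. The total is $(q-1+q^{-1})|I||B|$, which is not a power of $q$.

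Now take a triple as in the statement; one exists by Lemma~\ref{lem:sum}. Passing to a corner, we may assume that $e_1+e_2=1$. The $e_i$ are primitive. If they are conjugate, then $\pi_1\cong\pi_2$, and all four $B_{ij}$ have the same length, as do all four $I_{ij}$. Otherwise $B_{12},B_{21}\subseteq P$, and Lemma~\ref{lem:J} gives $J(\pi_1,\pi_2)=\sum_{B_{12}\times B_{21}}\sy{x,y}=|I_{12}||B_{21}|=|I_{21}||B_{12}|$. This is a power of $q$, so $\pi_1\not\cong\pi_2$.
\end{proof}

\begin{lem}\label{lem:mono}
Consider a step with $e_1,e_2\in\tilde B$. Let $X\subseteq A_{21}$ and $Y\subseteq A_{12}$ be submodules with $\sy{X\cap B,Y\cap\tilde I}=1$. Then the step does not decrease
\[
\ell(X\cap B)+\ell(I_{12})-\ell(Y\cap I).
\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:idem}\,(ii), $(X\cap B)/(X\cap\tilde B)$ embeds in the character group of $\tilde I_{12}/((Y\cap\tilde I)+I_{12})$.
\end{proof}

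Take $X=A_{21}$ and $Y=0$, and use Lemma~\ref{lem:sum} and \eqref{eq:h}. For any triple as in the first part of Lemma~\ref{lem:J} we obtain
\begin{equation}\label{eq:bounds}
\ell(I_{12})+\ell(B_{21})\leq rm_1m_2+h(\pi_1,\pi_2)\leq\ell(B_{12})+\ell(B_{21}).
\end{equation}

A \emph{correspondence} between two sets of atoms is a relation which preserves ranks and the function $h$, and in which every element of either set takes part.

\begin{prop}\label{prop:corr}
If $\C[\GL_N(\mfo_r)]\cong\C[\GL_N(\mfo'_r)]$ for all $N$, then there is a correspondence between the atoms over $\mfo_r$ and the atoms over $\mfo'_r$.
\end{prop}
\begin{proof}
Fix $m$, and let $\pi_1,\dots,\pi_k$ be the atoms over $\mfo_r$ of rank at most $m$, with ranks $m_i$. Choose primes $n_1,\dots,n_k$ such that
\begin{itemize}
\item[(a)] $n_i>(2rm^2+3)n_{i+1}$, and $n_k\geq7$ is large in terms of $r$, $m$ and $k$;
\item[(b)] $\sum n_im'_i=\sum n_im_i$ has only the solution $m'_i=m_i$ in positive integers;
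\item[(c)] $\sum n_in_jc_{ij}\neq0$ for all non-zero symmetric integer matrices with $|c_{ij}|\leq2rm^2$.
\end{itemize}
To do so, take $n_i\in[xC^{k-i},2xC^{k-i}]$ with $C=4rm^2+7$ and $x$ large. The $m'_i$ in (b) are then bounded independently of $x$. So (b) and (c) ask us to avoid the zeros of a fixed non-zero polynomial, while the number of primes in each interval tends to infinity.

Let $N=\sum n_im_i$ and $A=\M_N(\mfo_r)$. Lemma~\ref{lem:sum}, applied to $(A,0,1)$ and $n_i$ copies of each $\pi_i$, gives a complete sequence. By Lemma~\ref{lem:h} it has $B/P=\prod\M_{n_i}(\F_q)$. On the $i$th factor let $\rho$ be indexed by a single orbit of size $n_i$. By \eqref{eq:dim}, \eqref{eq:green} and \eqref{eq:h}, the resulting representation has dimension
\begin{equation}\label{eq:D}
D=\frac{|G_r|\,q^{-a/2}}{\prod_i(q^{n_i}-1)},\qquad a=rN^2-\sum_in_i+\sum_{i,j}n_in_jh(\pi_i,\pi_j).
\end{equation}

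\emph{The representations of dimension $D$.} Let $\pi(\tau,\rho)$ be any of them. The factors $q^u-1$ in the denominators \eqref{eq:green} for $\rho$ have product $\prod(q^{n_i}-1)$. By Zsigmondy's theorem \cite{Zs}, for $u>6$ some prime divides $q^u-1$ but no $q^v-1$ with $0<v<u$. Cancelling the largest factors successively, we see that the exponents are exactly $n_1,\dots,n_k$. A partition of size greater than one would give two exponents one of which properly divides the other, so no such partition occurs. Hence there is a set $S\subseteq\{1,\dots,k\}$ such that the simple factors of $B/P$ are the fields $\F_{q^{n_i}}$ for $i\in S$, together with algebras $\M_n(\F_q)$. The sizes $n$ are the sums of the $n_i$ over the blocks of a partition of the complement of $S$, and by (a) they determine this partition. For such a $\tau$, the number of $\rho$ giving dimension $D$ is
\[
\prod_{i\in S}(q^{n_i}-1)\prod_{i\notin S}c_i,\qquad c_i=(q^{n_i}-q)/n_i.
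\]
Let $t_S$ be the number of conjugacy classes of such $\tau$ with a given $S$.

\emph{A bound for $t_S$.} Lifting idempotents, matrix units and elements of order $q^{n_i}-1$ from $B/P$, we find in $B$ a subalgebra
\[
\Sigma\cong\prod_{i\in S}\mfo_r^{(n_i)}\times\prod_{i\notin S}\M_{n_i}(\mfo_r),
\]
where $\mfo_r^{(n)}$ is the unramified extension of degree $n$. The $i$th factor acts on a summand of $\mfo_r^N$ whose rank is a positive multiple of $n_i$, hence equal to $n_im_i$ by (b). So $\Sigma$ is unique up to conjugacy in $A$, and we may fix it. In a canonical step, two extensions $\theta^+$ with $\Sigma\subseteq B(\theta^+)$ differ by a character of $X/[\Sigma,X]$, where $X=I^+/I$. Since $\Sigma$ is separable over $\mfo_r$, the functor $X\mapsto X/[\Sigma,X]$ on bimodules is exact. By induction on $\ell(A/I)$, the number of completions of a triple which retain $\Sigma$ is at most $|X/[\Sigma,X]|$ with $X=A/I$. As $A/[\Sigma,A]$ is isomorphic to the centraliser of $\Sigma$, this gives
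\begin{equation}\label{eq:tS}
\log_qt_S\leq rm^2\Bigl(k+\sum_{i\in S}n_i\Bigr).
\end{equation}

\emph{Comparison with $\mfo'$.} Define $t'_S$ in the same way over $\mfo'_r$, with the same $N$ and $D$. It also satisfies \eqref{eq:tS}. For $0\leq j\leq k$ put
\[
X_j=\sum_{S\subseteq\{j+1,\dots,k\}}(t_S-t'_S)\prod_{i\in S}(q^{n_i}-1)\prod_{i>j,\ i\notin S}c_i.
\]
The hypothesis gives $X_0=0$. Modulo $q^{n_j}-1$ we have $n_jX_{j-1}\equiv n_jc_jX_j\equiv(1-q)X_j$, while (a) and \eqref{eq:tS} give $(q-1)|X_j|<q^{n_j}-1$. By induction all $X_j$ vanish, so $t'_\emptyset=t_\emptyset>0$.

Take a sequence counted by $t'_\emptyset$. A diagonal matrix unit of the $i$th factor of $\Sigma$ is primitive in $B$, and its corner defines an atom $\pi'_i$ of rank $m_i$. Formula \eqref{eq:D} holds equally with $\pi'_i$ in place of $\pi_i$. Since $|h|\leq rm^2$ by \eqref{eq:h}, condition (c) yields $h(\pi'_i,\pi'_j)=h(\pi_i,\pi_j)$.

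Call two atoms of rank at most $m$ \emph{similar} if they have the same rank and the same pairing with every atom of rank at most $m$. Dissimilar $\pi_i$ give dissimilar $\pi'_i$. By symmetry the two rings have equally many similarity classes, so each class over $\mfo'_r$ contains some $\pi'_i$. Relating $\pi_i$ to all atoms similar to $\pi'_i$ gives a correspondence in ranks at most $m$. For each $m$ there are only finitely many such correspondences, so K\"onig's lemma gives one for all ranks.
\end{proof}

\section{Nilpotent atoms and ramified descent}\label{sec:nilp}

Every atom contains a character $\psi_\beta$ of the $l$th congruence kernel. We call the atom \emph{regular} or \emph{nilpotent} if $\bar\beta$ is. Given two atoms, with matrices $\beta_1,\beta_2$, let $H_j$ be the length of the module of matrices $x$ over $\mfo_j$ with $\beta_1x=x\beta_2$. By trace duality it is symmetric in $\beta_1$ and $\beta_2$, and clearly $H_j\leq jH_1$.

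\begin{lem}\label{lem:crude}
We have $h(\pi_1,\pi_2)\leq rH_1$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:sum} to \eqref{eq:first}, with $i=l$ and $\beta=\beta_1\oplus\beta_2$. In the resulting terminal triple, the images of $I_{12}$ and $B_{21}$ modulo $\varpi^{l'}$ have length at most $H_{l'}$. For even $r$, \eqref{eq:h} now gives $h\leq2H_{l'}$. For odd $r$, the spaces $\{\bar x\mid\varpi^{l'}x\in I_{12}\}$ and $\{\bar y\mid\varpi^{l'}y\in B_{21}\}$ are orthogonal under $\tr\bar\beta[\bar x,\bar y]$, a pairing of rank $m_1m_2-H_1$. Their dimensions add up to at most $m_1m_2+H_1$, so $h\leq2H_{l'}+H_1$.
\end{proof}

The next proof is suggested by the theorem of Taussky and Zassenhaus \cite{TZ} on symmetric matrices intertwining a matrix with its transpose.

\begin{lem}\label{lem:regular}
An atom $\pi$ of rank $m$ is regular if and only if $h(\pi,\pi_2)\leq rm$ for all atoms $\pi_2$ of rank $m$. If $\pi$ is nilpotent, it suffices to consider nilpotent $\pi_2$.
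\end{lem}
\begin{proof}
If $\pi$ is regular, then $H_1\leq m$ and Lemma~\ref{lem:crude} applies. Suppose that it is not, and let $\pi_2$ be the atom whose trace at $g$ is that of $\pi$ at the transpose $g^{\mathsf T}$. Consider the anti-involution
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}^{*}=\begin{pmatrix}d^{\mathsf T}&b^{\mathsf T}\\c^{\mathsf T}&a^{\mathsf T}\end{pmatrix}
\]
of $A=\M_{2m}(\mfo_r)$. It preserves the triple \eqref{eq:first} for $i=r-1$ and the matrix $\beta\oplus\beta^{\mathsf T}$. Complete this triple as in Lemma~\ref{lem:sum}, choosing at each step the character of the second corner to be the transport by $*$ of that of the first. Then every triple which occurs is preserved by $*$. Let $X\subseteq A_{21}$ and $Y\subseteq A_{12}$ consist of the symmetric matrices. For $x\in X$ and $y\in Y$ we have $(1+xy)^*=1+yx$, so $\sy{x,y}=1$ whenever it is defined. By Lemma~\ref{lem:mono}, used twice, no step decreases
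\[
Q=\ell(I_{12})+\ell(I_{21})+\ell\Bigl(\frac{X\cap B}{X\cap I}\Bigr)+\ell\Bigl(\frac{Y\cap B}{Y\cap I}\Bigr).
\]

For a matrix $\gamma$ of size $n$ over $\F_q$, the map $x\mapsto\gamma x-x\gamma^{\mathsf T}$ sends symmetric matrices to alternating ones, so on symmetric matrices its kernel has dimension at least $n$. Now $\bar\beta$ is similar to a direct sum of two blocks with a non-zero intertwiner, which supplies a further, off-diagonal, solution. Thus the kernel has dimension at least $m+1$ for $\bar\beta$, and also for $\bar\beta^{\mathsf T}$. So at the start
\[
Q\geq2m^2+(r-2)m(m+1)+2(m+1)=rm^2+rm+2.
\]
At the end, the images of $X\cap P$ and $Y\cap P$ in $P/I$ are orthogonal, and $B_{12}/P_{12}$ has length at most one. Hence $Q\leq\ell(I_{12})+\ell(B_{21})+1$, and $h(\pi,\pi_2)\geq rm+1$.
\end{proof}

Let $\beta\in A=\M_N(\mfo_r)$ be nilpotent modulo $\varpi$. Let $\mfA$ be the parahoric algebra of matrices whose reductions preserve all the spaces $\bar\beta^i\F_q^N$, and let $\mfP$ be its radical. Then $\beta\in\mfP$, and $\mfA$ contains every matrix which commutes with $\beta$ modulo $\varpi$. Put
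\[
I_\beta=\begin{cases}\varpi^lA&\text{if $r$ is even},\\ \varpi^{l'}\mfA&\text{if $r$ is odd},\end{cases}\qquad B_\beta=I_\beta+\{a\in A\mid[\beta,a]\in\varpi^lA\}.
\]

\begin{lem}\label{lem:nilp}
The triple $(B_\beta,I_\beta,\psi_\beta)$ is admissible, and $B_\beta\cap\varpi^{l'}A=I_\beta$. Every nilpotent atom contains the character of such a triple. If $\beta_1,\beta_2$ are chosen in this way for $\pi_1,\pi_2$, then the triple of $\beta_1\oplus\beta_2$ satisfies
\begin{gather}
\ell(I_{12})+\ell(I_{21})=rm_1m_2+(l-l')H_1,\label{eq:Ilength}\\
h(\pi_1,\pi_2)\leq2H_l-(l-l')H_1.\label{eq:upper}
\end{gather}
\end{lem}
\begin{proof}
For even $r$ this follows from \eqref{eq:first} and \eqref{eq:bounds}. Let $r$ be odd. Then $\tr(\beta I_\beta^2)=0$, so $\psi_\beta$ is a character of $1+I_\beta$, and we may make a second step from \eqref{eq:first} with $i=l$. All extensions from $1+\varpi^lA$ to $1+I_\beta$ are obtained by changing $\beta$ within $\beta+\varpi^{l'}A$.

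The centraliser of $\bar\beta$ has dimension $\sum_i(\rank\bar\beta^i-\rank\bar\beta^{i+1})^2=\dim\mfA/\mfP$, so $[\beta,\mfA]+\varpi A=\mfP$. Since $I_\beta^\perp=\varpi^{l'}\mfP$, formula \eqref{eq:psibeta} shows that the new algebra is $B_\beta$. The centraliser lies in $\bar\mfA$, so $B_\beta\cap\varpi^{l'}A=I_\beta$. The same dimension formula gives $\dim\bar\mfA_{12}+\dim\bar\mfA_{21}=m_1m_2+H_1$, and hence \eqref{eq:Ilength}. Finally, $B_{12}/I_{12}$ consists of the reductions modulo $\varpi^{l'}$ of the intertwiners modulo $\varpi^l$, so it has length $H_l-H_1$. The same holds for $B_{21}/I_{21}$, and \eqref{eq:bounds} gives \eqref{eq:upper}.
\end{proof}

We can now describe the regular nilpotent atoms. Let $R=\mfo_r[[t]]$, with maximal ideal $\mfm$. Let $f$ be a monic polynomial whose reduction is a power of $t$, and write $\tr_f$ for the trace of $R/(f)$ over $\mfo_r$. If $\beta$ is multiplication by $t$ on $R/(f)$, then $B_\beta=\mfo_r[\beta]+I_\beta$, and $\mfo_r[\beta]$ is commutative and local. So $\Irr(B_\beta^\times\mid\psi_\beta)$ consists of characters. Those which are trivial on $\mu$ correspond to the characters $\Theta$ of $1+\mfm$ satisfying
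\begin{equation}\label{eq:Theta}
\Theta(1+fR)=1,\qquad\Theta(1+x)=\psi(\tr_f(tx))\quad\text{for }x\in\varpi^{l'}R.
\end{equation}
We denote the induced atom by $T(f,\Theta)$. Every regular nilpotent atom has this form. For a given atom, $f$ may be changed modulo $\varpi^l$, and the choice of $f$ determines $\Theta$. Put $Z_j=T(t^j,1)$.

\begin{lem}\label{lem:deep}
Let $T=T(f,\Theta)$ with $t^{2m}\mid f$. There is a $g\in\mfo_{l'}[t]$ such that
\[
h(T,\pi)=rN-\ell\bigl(g(\beta)\mfo_{l'}^N\bigr)
\]
for every nilpotent atom $\pi$ of any rank $N$ whose matrix $\beta$, chosen as in Lemma~\ref{lem:nilp}, satisfies $\beta^m=0$. For $f=t^{2m}$, every $g$ arises from some $\Theta$.
\end{lem}
\begin{proof}
Write $f=t^m\varphi$. The ideal $\varphi R/(f)$ has square zero and its elements have trace zero. Hence $a\mapsto\Theta(1+\varphi a)$ is an additive character of $\mfo_{l'}[t]/(t^m)$, and any such character can be prescribed. It has the form $\psi(\varpi^lc(ga))$, where $c$ denotes the coefficient of $t^{m-1}$.

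Let $t$ act on $V=\mfo_r^N$ by $\beta$. The homomorphisms $y\colon R/(f)\to V$ correspond to the vectors $v=y(1)$. The homomorphisms $x\colon V\to R/(f)$ correspond to the linear forms $\lambda$ on $V$, by $x(w)=\varphi\sum_{i<m}\lambda(\beta^iw)t^{m-1-i}$. The same descriptions hold modulo $\varpi^l$. We have $yx=0$, because $\varphi(\beta)=0$, and $xy$ is multiplication by $x(v)$. Thus $\Theta(1+xy)=\psi(\varpi^l\lambda(g(\beta)v))$. The sum of these values over $\lambda$ and $v$ modulo $\varpi^{l'}$ is $q^{2l'N}/|g(\beta)\mfo_{l'}^N|$. Now use Lemma~\ref{lem:J} and \eqref{eq:Ilength}, with $H_1=N$.
\end{proof}

Twisting all atoms by $\chi\circ\det$, where $\chi$ is an atom of rank one, does not change $J$. We may therefore normalise any correspondence so that $Z_1$ corresponds to $Z_1$, and we always do so.

\begin{lem}\label{lem:jordan}
A correspondence between the atoms over $\mfo_r$ and those over $\mfo'_r$ preserves regularity, nilpotency, and the Jordan type of $\bar\beta$ for nilpotent atoms.
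\end{lem}
\begin{proof}
We use primes for corresponding objects. Regularity is preserved by Lemma~\ref{lem:regular}. Let $\pi$ be nilpotent of rank $N$, so that $\beta^{rN}=0$. For $T=Z_{2rN}$, Lemma~\ref{lem:deep} gives $h(T,Z_1)=r$ and $h(T,\pi)=rN$. By Lemma~\ref{lem:crude}, the reduced matrix $\gamma$ of $T'$ has the eigenvalue $0$. The dimension of a regular representation is a power of $q$ times the index of the centraliser $\F_q[\gamma]^\times$ in the general linear group over $\F_q$ \cite[Section~4]{SS}. Since $T'$ is an atom, $\F_q[\gamma]$ is therefore local, and $T'$ is nilpotent. Lemma~\ref{lem:crude} and $h(T',\pi')=rN$ now show that $\pi'$ is nilpotent.

Fix $n\geq1$, and put $m=n+l'rN$. By Lemma~\ref{lem:deep}, with $g=\varpi^{l'-1}t^n$, there is a regular nilpotent atom $T$ of rank $8rm$ such that
\[
h(T,\pi_1)=rj-\rank\bar\beta_1^n
\]
for all nilpotent atoms $\pi_1$ of rank $j\leq4m$. Write $T'=T(f',\Theta')$. Since $Z_j$ corresponds to a regular nilpotent atom,
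\begin{equation}\label{eq:tests}
h(T',Z_j)=rj-\max(j-n,0)\qquad(j\leq4m).
\end{equation}
For this pair, \eqref{eq:upper} reads $h\leq rj-2\ell(f'\cdot\mfo'_l[t]/(t^j))$. Taking $j=4m$, we see that the module in question has length at most $2m$, so it is killed by $t^{2m}$. Thus $t^{2m}$ divides $f'$ over $\mfo'_l$, and we may assume that it does so over $\mfo'_r$.

Let $g'$ be given by Lemma~\ref{lem:deep}. By \eqref{eq:tests} for $j=n$ and $j=n+1$, we have $g'=t^ng_1$, where $g_1(0)$ has valuation $l'-1$. By the case $j=m$, the module $U=g_1\cdot\mfo'_{l'}[t]/(t^{m-n})$ has length $m-n$. As $t^{m-n-1}U\neq0$, its only submodules are the $t^dU$. So $\varpi'U=t^dU$ for some $d$, and $dl'\geq m-n$ because $\varpi'^{\,l'}U=0$. Hence $\varpi'g_1\equiv0$ modulo $t^{rN}$. It follows that $g'(\beta')$ is $\varpi'^{\,l'-1}\beta'^{\,n}$ times a unit, and so $h(T',\pi')=rN-\rank\bar\beta'^{\,n}$. Thus $\bar\beta^n$ and $\bar\beta'^{\,n}$ have the same rank for every $n$.
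\end{proof}

\begin{prop}\label{prop:descent}
Let $r\geq3$, let $n$ be even and prime to $p$, and put $s=n(r-1)$. Suppose that there is a correspondence between the atoms over $\mfo_r$ and those over $\mfo'_r$. Then there are units $c,c'$ such that, with
\[
\mfO=\mfo[\Pi],\quad\Pi^n=c\varpi,\qquad\mfO'=\mfo'[\Pi'],\quad\Pi'^{\,n}=c'\varpi',
\]
there is a correspondence between the nilpotent atoms over $\mfO_s$ and those over $\mfO'_s$.
\end{prop}
\begin{proof}
Let $\mathcal X$ be the set of nilpotent atoms for which all Jordan blocks of $\bar\beta$ have size $n$. It is preserved by the correspondence, by Lemma~\ref{lem:jordan}. Let $\pi\in\mathcal X$ have rank $nk$. Then $\mfA$ has $n$ blocks of size $k$, and $\mfP^n=\varpi\mfA$ and $(\mfP^i)^\perp=\mfP^{s+1-i}$ for $0\leq i\leq s+1$ \cite[Corollary~2.4, Lemma~3.1]{SS}. Put $I=\mfP^{s/2}$. Then $I^2\subseteq\varpi^{r-1}A\subseteq I\subseteq\varpi A$ and $\tr(\beta I^2)=0$. We can therefore make a second step from \eqref{eq:first} with $i=r-1$. For a suitable lift $\beta$ of $\bar\beta$, the atom $\pi$ contains the character of the admissible triple
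\[
(B,I,\psi_\beta),\qquad B=\{a\in\mfA\mid[\beta,a]\in\mfP^{s/2+1}\}.
\]
Lift $\beta$ to $\mfo$, and use the same letters for the preimages over $\mfo$ of these algebras and ideals. Put $y=\beta^n/\varpi\in\mfA$. Then $y\in B$ and $[y,B]\subseteq I$.

\emph{The element $\bar y$ has a single eigenvalue $c$, and $c\in\F_q$.} Let $\zeta\in\mfo_r[y]^\times$ have order prime to $p$. For $g\in B^\times$, the map $\zeta^i\mapsto\psi_\beta(\zeta^ig\zeta^{-i}g^{-1})$ is a homomorphism from $\langle\zeta\rangle$ to a $p$-group, so it is trivial. Thus $\zeta$ fixes the characters of all later triples, and it lies in the algebra of a terminal triple for $\pi$. Since $\pi$ is an atom, $\zeta\in\mu$. As $q>2$, it follows that $\mfo_r[y]$ is local with residue field $\F_q$.

\emph{The function $h$ detects equality of eigenvalues.} Take $\pi_1,\pi_2\in\mathcal X$, of ranks $nk_1,nk_2$ and with eigenvalues $c_1,c_2$, and form the triple for $\beta_1\oplus\beta_2$. We have $\dim\bar\mfA_{12}+\dim\bar\mfA_{21}=(n^2+n)k_1k_2$, and each off-diagonal block of $\mfP^i/\mfP^{i+1}$ has length $nk_1k_2$. So, over $\mfo_r$,
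\begin{equation}\label{eq:shift}
\ell(I_{12})+\ell(I_{21})=rn^2k_1k_2+nk_1k_2.
\end{equation}
If $c_1\neq c_2$, then $B_{12}=I_{12}$ and $B_{21}=I_{21}$, because $y$ is central modulo $I$. In this case $h=nk_1k_2$, by \eqref{eq:bounds}. Suppose that $c_1=c_2$. Choose a non-zero map intertwining the actions of $y$ on the cokernels of $\bar\beta_1$ and $\bar\beta_2$. Transport it to the other graded pieces by powers of $\beta$, and lift it to $x\in\mfA_{21}$. Then $[\beta,x]\in\mfP^2$. Writing $s/2-1=na+d$ with $0\leq d<n$, we have $\varpi^a\beta^dx\in B_{21}\smallsetminus I_{21}$, so $h>nk_1k_2$.

Hence $c$ depends only on $\pi$, and $\mathcal X$ splits into classes $\mathcal X_c$ which the correspondence matches with the classes over $\mfo'_r$. We shall see that $\mathcal X_c$ is non-empty for $c\neq0$. As $q>2$, some $\mathcal X_c$ with $c\neq0$ is then matched with some $\mathcal X'_{c'}$ with $c'\neq0$. It remains to identify $\mathcal X_c$ with the set of nilpotent atoms over $\mfO_s$, where we lift $c$ to $\mu$.

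\emph{The descent.} Let $\pi\in\mathcal X_c$. As $p\nmid n$, we can write $y=c(1+z)^n$ with $z$ in the radical of $\mfo[y]$. The element $\Pi=\beta(1+z)^{-1}$ satisfies $\Pi^n=c\varpi$ and $\mfP=\Pi\mfA$. It identifies $\mfo^{nk}$ with $\mfO^k$, and $\beta=\Pi(1+z)$, where $z\in\mfB=\M_k(\mfO)$ is nilpotent modulo $\Pi$. Conversely, every such $z$ gives a matrix $\beta$ of the required Jordan type with eigenvalue $c$.

Conjugation by $\Pi$ on $\mfA$ has order dividing $n$ and fixed ring $\mfB$. Averaging gives a decomposition $\mfA=\mfB\oplus\mathfrak C$ of $\mfB$-bimodules, compatible with the $\mfP^i$. On $\mathfrak C\cap\mfP^i$, the operator $a\mapsto\Pi^{-1}[\beta,a]$ is the sum of the invertible operator $a\mapsto a-\Pi^{-1}a\Pi$ and a commuting, topologically nilpotent one, so it is invertible. Therefore
\[
B=I+B_z,\qquad B_z=\{a\in\mfB\mid[z,a]\in\Pi^{s/2}\mfB\},\qquad I\cap B_z=\Pi^{s/2}\mfB.
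\]
The character $\psi_\mfO(x)=\psi(\tr_{\mfO/\mfo}\Pi x)$ is trivial on $\Pi^s\mfO$ but not on $\Pi^{s-1}\mfO$. Choose a character $\xi$ of $\mfO_s^\times$, trivial on $\mu$, with $\xi(1+x)=\psi_\mfO(x)$ for $x\in\Pi^{s/2}\mfO$. On $1+\Pi^{s/2}\mfB$ we then have $\psi_\beta=(\xi\circ\det)\psi_z$, where $\psi_z$ is formed with $\psi_\mfO$. So restriction followed by twisting identifies $\Irr(B^\times\mid\psi_\beta)$ with $\Irr(B_z^\times\mid\psi_z)$.

Inducing on both sides, we get a relation between representations of $\GL_{nk}(\mfo_r)$ and of $\GL_k(\mfO_s)$. It takes atoms to atoms in both directions, since the two inducing groups have orders with the same prime-to-$p$ part. Every element of $\mathcal X_c$ and every nilpotent atom over $\mfO_s$ takes part in it. For related pairs the sums in Lemma~\ref{lem:J} coincide, because $\det(1+ab)=\det(1+ba)$. So the two values of $J$ differ by a power of $q$. By Lemma~\ref{lem:h} the relation is a bijection, and by \eqref{eq:shift} it lowers $h$ by $nk_1k_2$. The same holds over $\mfo'$, and the proposition follows.
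\end{proof}

\section{Products of regular representations}\label{sec:prod}

In this section $r=2l\geq4$; the results will be applied to $\mfO_s$. Write $\res$ for the coefficient of $t^{-1}$ in $\mfo_r((t))$, and $\dot u$ for $du/dt$. If $f_1\equiv f$ modulo $\varpi^l$, then $T(f_1,\Theta_1)=T(f,\Theta)$ if and only if
\begin{equation}\label{eq:lift}
\Theta_1(u)=\Theta(u)\,\psi\bigl(\res\,(1-f_1/f)\,t\dot u/u\bigr)\qquad(u\in1+\mfm).
\end{equation}
To see this, let $\beta$ and $\beta+\delta$ be the two companion matrices, and recall that $\varpi^{2l}=0$. The value of $\psi_\beta$ at $u(\beta)^{-1}u(\beta+\delta)$ is $\psi(\tr\delta w(\beta))$, with $w=t\dot u/u$. Moreover $1-f_1/f=\tr\delta(t-\beta)^{-1}$, so $\tr\delta w(\beta)=\res\,(1-f_1/f)w$ for all $w\in R$. The last formula also gives
\begin{equation}\label{eq:trace}
\tr_{f_1}(w)-\tr_f(w)=\res\,(1-f_1/f)\dot w.
\end{equation}

Let $\mathcal M$ be the set of regular nilpotent atoms, with a unit of rank zero adjoined. Since \eqref{eq:lift} involves only $f_1/f$, the rule
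\[
T(f,\Theta)\,T(g,\Xi)=T(fg,\Theta\Xi)
\]
makes $\mathcal M$ a commutative monoid with cancellation. Central characters are multiplicative on $\mathcal M$. The set $\mathcal Y$ of elements of rank one consists of the characters of $(1+\mfp)/(1+\mfp^{r-1})$. All products of atoms below are taken in $\mathcal M$.

\begin{lem}\label{lem:divide}
Let $S,T\in\mathcal M$, with $S$ of rank $m\geq1$.
\begin{enumerate}
\item If $T$ has rank greater than $m$, then $S$ divides $T$ if and only if $h(S,T)=rm$.
\item If $T$ has rank $m$ and $T\neq S$, then $h(S,T)<h(S,S)=rm-1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $S=T(g,\Xi)$ and $T=T(f,\Theta)$. If $g$ does not divide $f$ modulo $\varpi^l$, then $h(S,T)\leq rm-2$ by \eqref{eq:upper}. So we may assume that $f=g\varphi$. The homomorphisms from $R/(g)$ to $R/(f)$ are multiplication by $\varphi a$, and those in the other direction are multiplication by $b$, for $a,b\in R/(g)$. With $\Lambda=\mfo_l[t]/(g)$, Lemma~\ref{lem:J} gives
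\[
J(T,S)=q^{rm\deg f}\sum_{a,b\in\Lambda}(\Theta/\Xi)(1+\varphi ab),
\]
where the characters are extended trivially to $\mu$. In case (i), the sum is $|\Lambda|^2=q^{rm}$ if and only if $\Theta/\Xi$ is trivial on $1+\varphi R$, that is, $T=S\,T(\varphi,\Theta/\Xi)$.

Let $\varphi=1$. For $\Theta=\Xi$, counting the terms gives $h(S,S)=rm-1$. For $\Theta\neq\Xi$, the sum over $b$ vanishes unless $\Theta/\Xi$ is trivial on the group $(1+a\Lambda)\cap\Lambda^\times$. This excludes all units $a$ and at least one non-unit, so the total is less than $q^{rm-1}$.
\end{proof}

We call $T(\varphi,\Theta)$ \emph{Eisenstein} if $\deg\varphi\geq2$ and $\varphi(0)\notin\mfp^2$.

\begin{lem}\label{lem:eis}
If $E$ is Eisenstein and $\chi\in\mathcal Y$, then $\chi$ is the only divisor of $\chi E$ of rank one.
\end{lem}
\begin{proof}
Suppose that $\chi E=\chi_1E_1$, with polynomials $t-a$, $\varphi$, $t-a_1$, $\varphi_1$. Put $f=(t-a)\varphi$ and $c=f(a_1)=(a_1-a)\varphi(a_1)$. Then $c\in\mfp^l$. Since $\varphi$ has valuation one at every point of $\mfp$, we get $a_1\equiv a$, and so $\varphi_1\equiv\varphi$, modulo $\varpi^{l-1}$. We may choose $\varphi_1$ so that $f_1=(t-a_1)\varphi_1$ equals $f-c$.

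Evaluate \eqref{eq:lift} at $u=1+x\varphi$, with $x\in\mfp^{l-1}$. Modulo each of the four polynomials, $x\varphi$ is divisible by $\varpi^l$, so \eqref{eq:Theta} applies to each factor. As $cx^2=0$, we obtain
\[
\psi\bigl(x\tr_{f_1}(t\varphi)\bigr)=\psi\bigl(x\tr_f(t\varphi)\bigr)\,\psi\bigl(cx\res(t\dot\varphi/f)\bigr).
\]
By \eqref{eq:trace}, this says that $\psi(cx\res(\varphi/f))=\psi(cx)$ is trivial. Hence $c\in\mfp^{l+1}$, and $a_1\equiv a$ modulo $\varpi^l$. We may now choose the polynomials afresh, with $a_1=a$ and $\varphi_1=\varphi$. Evaluating at $1+x\varphi$ for arbitrary $x\in\mfo_r$ gives $\chi_1=\chi$.
\end{proof}

\begin{lem}\label{lem:generate}
The Eisenstein atoms generate the group of fractions of $\mathcal M$.
\end{lem}
\begin{proof}
Sending $T(f,\Theta)$ to $f$ modulo $\varpi^l$ maps this group to $t^\Z(1+\varpi t^{-1}\mfo_l[t^{-1}])$. For $i\geq1$, $w\in t^{-1}\mfo_l[t^{-1}]$ and large $n$, the ratio of the Eisenstein polynomials $t^n+\varpi+\varpi^it^nw$ and $t^n+\varpi$ is $1+\varpi^iw$ modulo $\varpi^{i+1}$. Since the degrees $2$ and $3$ occur, the Eisenstein polynomials generate the target.

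The kernel consists of the ratios $T(f,\Theta)/T(f,\Theta_1)$, and $\Theta/\Theta_1$ embeds it in the group of continuous characters of $(1+\mfm)/(1+\varpi^lR)$. Ratios of Eisenstein atoms supply all characters which factor through a ring $R/(\varpi^l,t^n+\varpi)$. In this ring, which has uniformiser $t$ and length $nl$, an element $\varpi^iw$ with $i<l$ and $\bar w$ of order $d<n$ has valuation $ni+d<nl$. So these characters separate points, and hence generate the character group.
\end{proof}

\begin{prop}\label{prop:alpha}
A correspondence between the nilpotent atoms over $\mfo_r$ and those over $\mfo'_r$ induces a bijection $\alpha\colon\mathcal Y\to\mathcal Y'$, with $\alpha(Z_1)=Z_1$, such that for all $\chi_i,\omega_i\in\mathcal Y$
\[
\chi_1\cdots\chi_k=\omega_1\cdots\omega_k\iff\alpha(\chi_1)\cdots\alpha(\chi_k)=\alpha(\omega_1)\cdots\alpha(\omega_k).
\]
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:regular} and~\ref{lem:divide}, the correspondence restricts to a bijection $\Phi\colon\mathcal M\to\mathcal M'$ which preserves rank, and divisibility in both directions. For $T\in\mathcal M$ define $\alpha_T\colon\mathcal Y\to\mathcal Y'$ by $\Phi(T\chi)=\Phi(T)\alpha_T(\chi)$.

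Let $E$ be Eisenstein, and write $\Phi(T\chi E)=\Phi(T)D$. By Lemma~\ref{lem:eis}, $T\chi$ is the only element of its rank which is a multiple of $T$ and a divisor of $T\chi E$. Hence $\alpha_T(\chi)$ is the only divisor of $D$ of rank one. But $\alpha_{TE}(\chi)$ divides $D$ too, so $\alpha_{TE}=\alpha_T$. By Lemma~\ref{lem:generate}, for any $T$ there are products $E_1,E_2$ of Eisenstein atoms with $TE_1=E_2$. Thus $\alpha_T$ is independent of $T$, and equal to $\alpha=\Phi|_{\mathcal Y}$. It follows that $\Phi(\chi_1\cdots\chi_k)=\alpha(\chi_1)\cdots\alpha(\chi_k)$.
\end{proof}

\begin{lem}\label{lem:recover}
If $p>2r$ and a bijection $\alpha$ as in Proposition~\ref{prop:alpha} exists, then $\mfo_{r-2}\cong\mfo'_{r-2}$.
\end{lem}
\begin{proof}
Let $\Log$ be the logarithm series truncated to degrees less than $r$. Then $\mathcal Y$ consists of the characters $\chi_a=\psi(a\Log(\cdot))$, for $a\in\mfp/\mfp^{r-1}$, and $\chi_a$ has polynomial $t-a$. Put
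\[
v(a)=(a,a^2,\dots,a^{r-1})\in\mfp/\mfp^{r-1}\oplus\bigoplus_{j=2}^{r-1}\mfp^j/\mfp^r.
\]
We claim that two products $\prod\chi_{a_i}$ and $\prod\chi_{b_i}$ of the same rank are equal if and only if $\sum v(a_i)=\sum v(b_i)$. Lift the $a_i$ and $b_i$ to $\mfo_r$, let $f$ and $f_1$ be the two polynomials, and put $d_j=\sum b_i^j-\sum a_i^j\in\mfp^j$. Then $\Log(f_1/f)=-\sum_{j<r}d_jt^{-j}/j$. So $f_1\equiv f$ modulo $\varpi^l$ if and only if all $d_j$ lie in $\mfp^l$, and in that case $1-f_1/f=\sum_{j<r}d_jt^{-j}/j$. For $u\in1+\mfm$ write $\Log u=\sum u_jt^j$, so that $t\dot u/u\equiv\sum ju_jt^j$ modulo $\mfm^r$. Then $\Theta_1(u)/\Theta(u)=\psi(\sum u_jd_{j+1})$, and \eqref{eq:lift} becomes
\[
\psi\Bigl(\sum_{j=0}^{r-2}\frac{u_jd_{j+1}}{j+1}\Bigr)=1.
\]
As $\Log u$ ranges over all of $\mfm/\mfm^r$, the claim follows.

View $\alpha$ as a map $\mfp/\mfp^{r-1}\to\mfp'/\mfp'^{\,r-1}$, so that $\alpha(0)=0$. By the claim, $v(a)\mapsto v(\alpha(a))$ extends to an injective additive map $L=(L_1,\dots,L_{r-1})$ on the group generated by the $v(a)$. Let $v_j(a)$ be the vector whose $j$th coordinate is $a^j$ and whose other coordinates vanish. For $\nu\in\Z$ we have $v(\nu a)=\sum\nu^jv_j(a)$. Since $p>r$, the $v_j(a)$ lie in the domain of $L$, and
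\[
\alpha(\nu a)^i=\sum_{j=1}^{r-1}\nu^jL_i(v_j(a)).
\]
The two sides of $\alpha(\nu a)^i=\alpha(\nu a)^{i-1}\alpha(\nu a)$ are thus polynomials in $\nu$ of degree less than $p$, and we may compare coefficients. Writing $\lambda(a)=L_1(v_1(a))$, we get $L_i(v_1(a))=0$ for $i\geq2$, and $L_2(v_2(a))=\lambda(a)^2$. By the first equation, $\lambda$ is an additive bijection. By polarising the second, we see that $\lambda(a)\lambda(b)\in\mfp'^{\,2}/\mfp'^{\,r}$ depends only on $ab$. In particular,
\[
\lambda(\varpi x)\lambda(\varpi y)=\lambda(\varpi)\lambda(\varpi xy).
\]
Since $\lambda$ is onto, this forces $\lambda(\varpi)$ to be a uniformiser. Then $x\mapsto\lambda(\varpi x)/\lambda(\varpi)$ is a ring isomorphism $\mfo_{r-2}\to\mfo'_{r-2}$.
\end{proof}

\section{Dependence on the ring}\label{sec:ring}

\begin{thm}\label{thm:ring}
Let $\mfo$ and $\mfo'$ have the same residue field $\F_q$, and let $r\geq3$. Consider the statement
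\begin{equation}\label{eq:onn}
\C[\GL_N(\mfo_r)]\cong\C[\GL_N(\mfo'_r)]\quad\text{for all }N\geq1.
\end{equation}
\begin{enumerate}
\item If $\mfo_{r-1}\cong\mfo'_{r-1}$, then \eqref{eq:onn} holds.
\item If $p>8r$, then \eqref{eq:onn} holds if and only if $\mfo_{r-1}\cong\mfo'_{r-1}$.
\item Let $p$ be odd, let $\mfo$ have characteristic $p$, and let $\mfo'$ have characteristic $0$ and absolute ramification index $e<(r-1)(1-1/p)^2$. Then \eqref{eq:onn} fails.
\end{enumerate}
In particular, \eqref{eq:onn} fails for $\F_q[[t]]$ and $W(\F_q)$ when $p\geq5$ and $r\geq3$, and when $p=3$ and $r\geq4$.
\end{thm}
\begin{proof}
(i) If $p\notin\mfp^2$, then both rings are $W=W(\F_q)$. So assume that $p\in\mfp^2$, and identify $\mfo_{r-1}$ with $\mfo'_{r-1}$. Choose surjections from $W[x]$ to $\mfo_r$ and $\mfo'_r$ which send $x$ to uniformisers and induce the same map to $\mfo_{r-1}$. The kernel of that map is $\mfa=(x^{r-1},E)$, where we may choose $E\in p+x^2W[x]$ to vanish in $\mfo_r$. In $\mfo'_r$ we have $E=cx^{r-1}$ for some $c\in\F_q$.

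The finite local ring $\Lambda=W[x]/(p,x)\mfa$ maps onto $\mfo_r$ and $\mfo'_r$, and onto $W/p^2$ by $x\mapsto0$. In particular, the image of $\mfa$ in $\Lambda$ has $\F_q$-basis $x^{r-1},E$. The characters of the corresponding congruence subgroup of $\GL_N(\Lambda)$ are
\[
\phi_{b,b'}(1+Xx^{r-1}+YE)=\psi_0(\tr(bX+b'Y)),\qquad b,b'\in\M_N(\F_q),
\]
where $\psi_0$ is a fixed non-trivial character of $\F_q$. The irreducible representations of $\GL_N(\mfo_r)$ are those of $\GL_N(\Lambda)$ which contain some $\phi_{b,0}$, and those of $\GL_N(\mfo'_r)$ are the ones which contain some $\phi_{b,cb}$. Both characters have as stabiliser the preimage $H$ of the centraliser of $b$. Their ratio $\phi_{0,cb}$ is inflated from $\GL_N(W/p^2)$. Singla \cite{Si1} proved that in this group every character of the congruence kernel extends to a character of its stabiliser. Hence $\phi_{0,cb}$ extends to $H$. Twisting by an extension gives a dimension-preserving bijection $\Irr(H\mid\phi_{b,0})\to\Irr(H\mid\phi_{b,cb})$, and (i) follows by Clifford theory.

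For the other parts, assume that \eqref{eq:onn} holds. Let $n$ be even and prime to $p$, and put $s=n(r-1)$. Propositions~\ref{prop:corr}, \ref{prop:descent} and~\ref{prop:alpha} give a bijection $\alpha$ for the rings $\mfO_s$ and $\mfO'_s$.

(ii) Take $n=4$. Then $p>2s$, so Lemma~\ref{lem:recover} gives $\mfO_{4r-6}\cong\mfO'_{4r-6}$. If $p$ vanishes in these rings, then it vanishes in $\mfo_{r-1}$ and $\mfo'_{r-1}$, which are therefore both isomorphic to $\F_q[t]/(t^{r-1})$. Otherwise $\mfo$ and $\mfo'$ have the same absolute ramification index $e\leq r-2$. Up to automorphisms of $\F_q$, the ring $\mfO_{4r-6}$ determines the class of $\Pi^{4e}/p$ in $\F_q^\times/(\F_q^\times)^e$, which is the class of $\varpi^e/p$. Since $e<p$, the ramification is tame, and this class determines $\mfo$. So in this case $\mfo\cong\mfo'$. The converse is (i).

(iii) Here $\mfO=\F_q[[\Pi]]$. Put $d=s-\lceil s/p\rceil$. The $p$th powers in $1+\Pi\mfO$ are the series in $\Pi^p$, so at least $q^{(d-1)(1-1/p)}$ characters $\chi$ of $(1+\Pi\mfO)/(1+\Pi^d\mfO)$ have order dividing $p$. Write such a $\chi$ as $T(t-a,\Theta)$. Since $d\geq s/2$, condition \eqref{eq:Theta} gives $a\in\Pi^{s-d}\mfO$, so $(t-a)^p=t^p$ over $\mfO_s$. Also $\Theta^p=1$. Thus the product of $p$ copies of $\chi$ in $\mathcal M$ is $Z_1^p$, and so the same is true of $\alpha(\chi)$ in $\mathcal M'$. Taking central characters, we see that the character $\alpha(\chi)$ has order dividing $p$.

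Now $1+\Pi'\mfO'$ is the product of a finite cyclic group and a free $\Z_p$-module of rank $ne\log_pq$. It therefore has at most $pq^{ne}$ characters of order dividing $p$. Since $\alpha$ is injective,
\[
(d-1)(1-1/p)\leq ne+1.
\]
Dividing by $n$ and letting $n$ tend to infinity gives $(r-1)(1-1/p)^2\leq e$, contrary to the hypothesis.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:main} holds for every finite $\mfo$-algebra. It therefore also applies to the parahoric subgroups of $G_r$, and to the automorphism groups of finite $\mfo$-modules considered in \cite{On}. For regular $\beta$, the construction of \cite{SS} has the advantage that its groups are given by closed formulas in $\beta$. As a result, the dimensions and multiplicities of the regular representations depend only on $q$ \cite[Section~5]{SS}. Theorem~\ref{thm:ring} shows that the data for general $\beta$ cannot be described in terms of the residue field alone.

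Our proof does not produce a useful value of $N$ at which the group algebras differ. For $\F_q[[t]]$ and $W(\F_q)$ with $r$ fixed, the least such $N$ tends to infinity with $p$, by \cite{Had}. We have not decided whether the equivalence in Theorem~\ref{thm:ring}\,(ii) holds for $p\leq8r$, and part (iii) says nothing when $p=2$ or $(p,r)=(3,3)$. Finally, Onn \cite{On} conjectured that the polynomials giving the dimensions have degree at most $r\binom N2$. Corollary~\ref{cor:dim} does not give this bound.

\end{document}
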